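\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\pr}{\mathbb P}
\newcommand{\ex}{\mathbb E}
\newcommand{\Pre}{\mathbb P^{\rm re}}
\newcommand{\Pid}{\mathbb P^{\rm id}}
\newcommand{\kk}{\mathcal K}
\newcommand{\proof}{\noindent{\bf Proof.}\ }
\newcommand{\ep}{\hfill$\Box$\medskip}

\title{Comparing a key-alternating cipher with dependent round keys to a random permutation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A key-alternating cipher on $N$ points, built from $r$ independent public random permutations and $r+1$ independent round keys, cannot be told from a random permutation until about $N^{r/(r+1)}$ queries have been made. In practice, the round keys are all derived from one short key. Whether the same threshold holds when they are equal has been an open problem for every $r\ge3$. In this paper, we show that it does, up to a logarithmic factor. Indeed, it is enough that each round key be uniformly distributed, however the keys depend on one another. The main step is an estimate obtained from stopped likelihood ratio martingales.
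\end{abstract}

\section{Introduction}

Many block ciphers, including the Advanced Encryption Standard, alternate between adding a secret round key to the data and applying a publicly known permutation. The standard way of assessing this design is to replace the public permutations by random ones, and to ask how many evaluations an observer needs in order to tell the cipher from a further, unrelated random permutation. This is a question about the total variation distance between the path distributions of two random processes. For one round, on a set of $N$ points, Even and Mansour~(1997) showed that order $\sqrt N$ queries are needed.

For $r$ rounds with independent keys, the answer is also known. Bogdanov {\it et al.}~(2012) proved that order $N^{2/3}$ queries are needed if $r\ge2$, gave an attack using order $N^{r/(r+1)}$ queries, and conjectured that this exponent is correct. After advances by Steinberger~(2012) and by Lampe, Patarin and Seurin~(2012), the conjecture was proved by Chen and Steinberger~(2014). Their bound was sharpened by Hoang and Tessaro~(2016).

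Real ciphers do not have independent round keys, and some use the same key in every round. Dunkelman, Keller and Shamir~(2012) observed that equal keys suffice if $r=1$. Chen, Lampe, Lee, Seurin and Steinberger~(2014) reached $N^{2/3}$ with equal keys for $r=2$, by means of a Fourier analytic `sum-capture' inequality. Tessaro and Zhang~(2021) generalized this inequality, and obtained the exponent $r/(r+1)$ for classes of round keys that are $(r-1)$-wise or, for large enough $r$, $(r-2)$-wise independent. The length of the key thus still grows linearly with $r$. Yu {\it et al.}~(2023) and Naito, Sasaki and Sugawara~(2024) allow the permutations to coincide, but also use long keys. For equal round keys, we know of no earlier bound beyond $N^{2/3}$, whatever the number of rounds.

In this paper, we establish the exponent $r/(r+1)$ for every $r$, and for every joint distribution of the round keys that has uniform marginals. Our argument has a parallel in the approach used for epidemics by Barbour and Utev~(2004) and Barbour~(2007). There, the coupling of Ball and Donnelly~(1995) fails at the first repeated contact, after about $\sqrt N$ steps. The approximation is carried further by writing the likelihood ratio as a product of one-step factors of mean one, and by stopping the resulting martingale when its increments can no longer be controlled. For ciphers, the obvious coupling also fails after about $\sqrt N$ steps, when a value used inside the cipher first coincides with one that the observer has queried.

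We use likelihood ratios twice. One use is to compare the cipher with the random permutation. In cryptography, this is Patarin's~(2008) coefficients~H technique, and our Lemma~\ref{ratio} is a version of an estimate of Chen and Steinberger~(2014). It reduces the problem to counting certain chains among the observer's data, which is easy for independent keys, and has been the obstacle for dependent ones. The other use is to count these chains. We compare the observer's experiment with experiments in which the answers are biased towards completing chains, the bias being stopped for each key separately. The resulting bounds are combined by summing over short descriptions, in the spirit of the compression arguments of Gennaro and Trevisan~(2000), and are then applied to randomly thinned sets.

\section{The Even--Mansour model}

Fix $r\ge1$, and let $G$ be an abelian group of order $N\ge2$; the usual choice is $\{0,1\}^n$. Let $P_1,\dots,P_r$ be independent uniform random permutations of $G$. For $\kappa=(\kappa_0,\dots,\kappa_r)\in G^{r+1}$, define
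\[
 E_\kappa(x):=\kappa_r+P_r\bigl(\kappa_{r-1}+\cdots+P_2(\kappa_1+P_1(\kappa_0+x))\cdots\bigr).
\]
The key $K=(K_0,\dots,K_r)$ is independent of the permutations, and we assume only that
\begin{equation}\label{unif}
 \mbox{each $K_i$ is uniformly distributed on $G$.}
\end{equation}
This allows $K_0=\dots=K_r$. It also allows $K_i=\gamma_i(K_0)$ for arbitrary bijections $\gamma_i$, linear or not.

In the {\em real} experiment, we set $P_0:=E_K^{-1}$. In the {\em ideal} experiment, $P_0$ is a uniform random permutation, independent of $K,P_1,\dots,P_r$. An observer, with unlimited computing power, adaptively asks for values $P_i(u)$ (forward queries) or $P_i^{-1}(v)$ (backward queries). At most $q_i$ queries may concern $P_i$, where $1\le q_i\le N$ and $q_1=\dots=q_r=q$. The list $\tau$ of queries and answers is the {\em transcript}. We write $\Pre$ and $\Pid$ for the distributions of $(\tau,K)$ in the two experiments. A bound on $d_{TV}(\Pre,\Pid)$ thus limits the observer's advantage even if the key is disclosed at the end.

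In proving upper bounds, we may suppose that the observer is deterministic, never asks for a pair $(u,P_i(u))$ that has already been returned, and uses all the queries allowed. The $q_i$ pairs $(u,v)$ with $P_i(u)=v$ that are revealed form the {\em table} $Q_i$, and are called its {\em entries}. Indices of tables and of round keys are taken modulo $r+1$.

For $1\le l\le r+1$, a {\em chain} for $\kappa$ on the tables $Q_i,\dots,Q_{i+l-1}$ is a sequence of entries $(u_h,v_h)\in Q_h$, $i\le h\le i+l-1$, in which successive entries satisfy $u_{h+1}=v_h+\kappa_h$. We call $\kappa$ {\em $\lambda$-regular} for $\tau$ if, for all such $i$ and $l$, the number of these chains is at most
\begin{equation}\label{regular}
 (\lambda/N)^{l-1}\,q_i\cdots q_{i+l-1}.
\end{equation}

With independent round keys, a given sequence of $l$ entries is a chain with probability $N^{-(l-1)}$, so that regularity follows from Markov's inequality. With equal keys, the first link determines all the others, and the probability is either $0$ or $1/N$. Everything then depends on how much additive structure the observer can build into the tables. Theorem~\ref{chains} shows that most keys are nonetheless regular. From this, we deduce in Theorem~\ref{main} that the total variation distance is at most a power of $\log N$ times
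\begin{equation}\label{psi}
 \psi:=\Bigl(\frac{q_0q^r}{N^r}\Bigr)^{1/(r+1)}+\frac{q_0+q}{N}.
\end{equation}
Theorem~\ref{attack} confirms that the resulting threshold is the right one, and Theorem~\ref{local} gives a local form of the approximation.

Throughout, $\ell:=\lceil\log_2N\rceil$ and $(N)_t:=N(N-1)\cdots(N-t+1)$. Constants denoted by $C_r$ depend only on $r$, as does the meaning of `$N$ large'.

\section{Counting chains}

In this section, we work in the ideal experiment, with $q_0+q\le N/2$. Given the past, each answer is then uniformly distributed on a set of at least $N/2$ points. Let $\kappa^1,\dots,\kappa^N$ be independent copies of $K$, independent of the experiment. The probability that $K$ is not regular is the expected proportion of indices $k$ for which $\kappa^k$ is not regular, and it is this proportion that we bound.

A {\em segment} of length $j$, $0\le j\le r-1$, consists of $j$ consecutive tables, together with their position in the cycle; there are $r(r+1)$ segments. When discussing a segment, we shift all indices cyclically, so that its tables are $Q_1,\dots,Q_j$ and its neighbours are $Q_0$ and $Q_{j+1}$, and we write $n_h:=|Q_h|$. These $j+2$ tables are distinct. After the shift, the table of the cipher may be any one of them, or none.

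For $A,B\subset G$, a {\em $k$-path} from $A$ to $B$ consists of a starting point $v_0\in A$, entries $(u_h,v_h)\in Q_h$ for $1\le h\le j$, and an end point $u_{j+1}\in B$, such that
\[
 u_{h+1}=v_h+\kappa^k_h,\qquad 0\le h\le j.
\]
For given $k$, a path is determined by any one of its components. Let $F_k(A,B)$ be the number of $k$-paths. We begin with some simple bounds, the last of which is a sum-capture inequality.

\begin{lemma}\label{basic}
For $N$ large, the following all hold with probability at least $1-1/N$.

\noindent{\rm(1)} For each $i$ and each $g\in G$, at most $\ell$ indices $k$ have $\kappa^k_i=g$.

\noindent{\rm(2)} For each segment and all $x,y\in G$, $\sum_kF_k(\{x\},\{y\})\le\ell^2$.

\noindent{\rm(3)} For each segment of length $1$ and all $A,B\subset G$,
\[
 \sum_kF_k(A,B)\le 2\ell n_1|A||B|/N+\ell^2\sqrt{n_1|A||B|}.
\]
\end{lemma}

\proof
By \eqref{unif}, part (1) fails with probability at most $(r+1)N/\ell!$, and $\ell!$ grows faster than any power of $N$. Condition on keys for which (1) holds.

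For $j=0$, (2) follows from (1). For $j\ge1$, condition also on $P_1,\dots,P_{j-1}$. These determine the point $z_k$ at which a $k$-path from $x$ would enter $Q_j$, and the path can end at $y$ only if $(z_k,y-\kappa^k_j)$ lies on the graph of $P_j$. There are at most $N$ such pairs, so the probability that $\ell$ distinct ones lie on the graph is at most $\binom N\ell/(N)_\ell=1/\ell!$. By (1), each pair arises from at most $\ell$ indices. Summing over the segments and over $x$ and $y$ shows that (2) fails with probability $o(1/N)$.

For (3), let $(u,v)$ be the $s$-th entry of $Q_1$ to be revealed, and define the $N\times N$ matrix
\[
 X_s(x,y):=\#\{k\colon\ x+\kappa_0^k=u,\ v+\kappa_1^k=y\}.
\]
Then $\sum_kF_k(A,B)=\sum_s\mathbf 1_A^TX_s\mathbf 1_B$. By (1), the row and column sums of $X_s$ are at most $\ell$, and hence so is its operator norm. Let $\overline X_s$ be the conditional expectation of $X_s$, given everything observed before that query is answered. Whichever of $u$ and $v$ is chosen by the observer, (1) shows that $\overline X_s(x,y)\le2\ell/N$ for all $x,y$.

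The matrix Azuma inequality (Tropp 2012, Theorem~7.1, applied to the symmetric dilation) states that a sum of $n$ martingale differences, each an $N\times N$ matrix of norm at most $R$, has norm at least $t$ with probability at most $2N\exp\{-t^2/(8nR^2)\}$. Hence $\|\sum_s(X_s-\overline X_s)\|\le\ell^2\sqrt{n_1}$, except with probability $2Ne^{-\ell^2/32}=o(1/N)$, and (3) follows.
\ep

For longer segments, a single answer can complete many paths at once, so that the number of paths has large jumps. We therefore count the entries that the paths use, rather than the paths themselves. Regarding the tables as relations, define the sets reached forwards from $A$ and backwards from $B$ by
\begin{equation}\label{reach}
\begin{aligned}
 A_{k,0}&:=A, & A_{k,h}&:=Q_h(A_{k,h-1}+\kappa^k_{h-1}),\\
 B_{k,j}&:=B, & B_{k,h-1}&:=Q_h^{-1}(B_{k,h}-\kappa^k_h),\qquad 1\le h\le j.
\end{aligned}
\end{equation}

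\begin{lemma}\label{entries}
For $N$ large, the following holds with probability at least $1-1/N$, simultaneously for all segments of length $j\ge1$, all $A,B\subset G$ and all non-empty $\kk\subset\{1,\dots,N\}$. The number of entries that lie on some $k$-path from $A$ to $B$ with $k\in\kk$ is at most
\[
 \{(r+6)\ell\}^j\Bigl(|A|+|B|+\sum_{h=0}^j\max_{k\in\kk}|A_{k,h}|\,\max_{k\in\kk}|B_{k,h}|\Bigr).
\]
\end{lemma}

\proof
Condition on $\kappa^1,\dots,\kappa^N$. A {\em scheme} consists of a segment, non-empty sets $A,B\subset G$, integers $f_h,g_h\in[0,N]$ for $0\le h\le j$, and a set $D$ of triples $(h,u,v)$, to be thought of as guesses at entries of $Q_1,\dots,Q_j$. Its size is $s:=|A|+|B|+|D|$, and we write $\Phi:=\sum_{h=0}^jf_hg_h$.

Fix a scheme. Just before each answer is given, compute sets $\widetilde A_{k,h}$ and $\widetilde B_{k,h}$ as in \eqref{reach}, using the entries revealed so far together with the guesses in $D$. We assign a {\em target} to the query as follows, where $1\le h\le j$.

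\begin{itemize}
\item If the query asks for $P_h(u)$, call $k$ active if $u\in\widetilde A_{k,h-1}+\kappa^k_{h-1}$, if $|\widetilde B_{k,h}|\le g_h$, and if $k$ has been active at fewer than $f_h$ earlier forward queries to $P_h$. The target is the union of the sets $\widetilde B_{k,h}-\kappa^k_h$ over the active $k$.
\item If the query asks for $P_h^{-1}(v)$, call $k$ active if $v\in\widetilde B_{k,h}-\kappa^k_h$, if $|\widetilde A_{k,h-1}|\le f_{h-1}$, and if $k$ has been active at fewer than $g_{h-1}$ earlier backward queries to $P_h$. The target is the union of the sets $\widetilde A_{k,h-1}+\kappa^k_{h-1}$ over the active $k$.
\end{itemize}

All other queries have empty target. Because of the stopping rules, each index contributes at most $2\Phi$ to the sum of the sizes of the targets. Let $I_t$ be the indicator that the $t$-th answer hits its target, and let $p_t$ be the conditional probability of this event, given the past. Since $p_t$ is at most $2/N$ times the size of the target, we always have
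\begin{equation}\label{compensator}
 \sum_tp_t\le4\Phi.
\end{equation}

Now consider the experiment in which, at each query, the possible answers in the target are given twice the weight of the others. Its likelihood ratio with respect to the ideal experiment,
\[
 L_t:=\prod_{i\le t}\frac{2^{I_i}}{1+p_i},
\]
is a non-negative martingale with mean $1$. If $H:=\sum_tI_t$, then by \eqref{compensator} its final value is at least $2^He^{-4\Phi}\ge2^{H-6\Phi}$. Hence $\pr[H\ge6\Phi+z]\le2^{-z}$ for all $z\ge0$.

The number of schemes of size $s\ge2$ is at most
\[
 r(r+1)(N+1)^{2r}(2N+rN^2)^s\le N^{(r+4)s}.
\]
Take $z=(r+5)s\ell$, and note that $\sum_{s\ge2}N^{-s}\le1/N$. It follows that, with probability at least $1-1/N$,
\begin{equation}\label{hits}
 H\le6\Phi+(r+5)\ell\,(|A|+|B|+|D|)\qquad\mbox{for every scheme.}
\end{equation}
On this event, we are free to choose the scheme after seeing the whole transcript.

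Given a segment and non-empty $A$, $B$ and $\kk$, set $f_h:=\max_{k\in\kk}|A_{k,h}|$ and $g_h:=\max_{k\in\kk}|B_{k,h}|$. Let $W_i$ be the set of entries that are among the last $i$ to be revealed on some $k$-path from $A$ to $B$ with $k\in\kk$. Thus $W_0$ is empty, and $W_j$ is the set to be bounded. We claim that, for the scheme with $D=W_i$, every entry $e\in W_{i+1}\setminus W_i$ results from a hit.

Indeed, $e$ lies on a $k$-path, with $k\in\kk$, all of whose other entries either precede $e$ or belong to $D$. Suppose that $e=(u,v)$ comes from a forward query to $P_h$. At the time of this query, we then have
\[
 u\in\widetilde A_{k,h-1}+\kappa^k_{h-1}\quad\mbox{and}\quad v\in\widetilde B_{k,h}-\kappa^k_h.
\]
Since $D$ consists of true entries, the sets with a tilde are always contained in those without. Hence $|\widetilde B_{k,h}|\le g_h$. For the same reason, the answers to the earlier forward queries to $P_h$ at which $k$ was active are distinct elements of $A_{k,h}\setminus\{v\}$, so that there are fewer than $f_h$ of them. Thus $k$ is active, and $v$ is in the target. For a backward query, the argument is the same, with $|\widetilde A_{k,h-1}|\le f_{h-1}$, and with the earlier answers lying in $B_{k,h-1}\setminus\{u\}$.

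Writing $w_i:=|A|+|B|+\Phi+|W_i|$, we deduce from \eqref{hits} that $w_{i+1}\le(r+6)\ell\,w_i$. The lemma follows after $j$ steps.
\ep

Lemma~\ref{entries} says nothing if $A$ and $B$ are as large as the tables. However, since it holds for all sets at once, it can be applied to sparse random subsets of $A$ and $B$. This leads to the following theorem.

\begin{theorem}\label{chains}
If \eqref{unif} holds and $2\le\lambda\le N/(q_0+q)$, then
\[
 \Pid[K\mbox{ is not $\lambda$-regular for }\tau]\le C_r\ell^{2r+6}/\lambda.
\]
\end{theorem}

\proof
Define
\[
 \theta:=\lambda/N,\qquad \Gamma:=33r(r+6)^{r-1}\ell^{r+3},\qquad\beta:=2\Gamma^2/\lambda.
\]
We may suppose that $N$ is large and that $\beta\le1$, since otherwise the bound is trivial. Fix a transcript and keys $\kappa^1,\dots,\kappa^N$ for which the conclusions of Lemmas~\ref{basic} and~\ref{entries} hold. We prove the following statement by induction on $j$: for each segment of length $j$, and all sets $A,B$ of sizes $a\le n_0$ and $b\le n_{j+1}$,
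\begin{equation}\label{claim}
 F_k(A,B)\le\theta^{j+1}ab\,n_1\cdots n_j\quad\mbox{for all but at most $c_j\beta N$ indices $k$.}
\end{equation}
Here $c_0=c_1=2$ and $c_j=(2j+1)c_{j-1}+2$ for $j\ge2$. The exceptional indices may depend on $A$ and $B$, and we can take $a,b\ge1$.

We make repeated use of the fact that, for non-negative integers $x_k$ and $S>0$,
\begin{equation}\label{markov}
 \sum_kx_k\le\beta N+S\quad\mbox{implies}\quad\#\{k\colon x_k>S/(\beta N)\}\le2\beta N.
\end{equation}
This is because an integer exceeding $S/(\beta N)$ is at least $\frac12\{1+S/(\beta N)\}$.

For $j=0$, Lemma~\ref{basic}(1) gives $\sum_kF_k(A,B)\le\ell ab$, and \eqref{claim} follows from \eqref{markov}, since $\ell/\beta\le\lambda$. For $j=1$, write $\mu:=n_1ab/N$. Lemma~\ref{basic}(3) gives
\[
 \sum_kF_k(A,B)\le2\ell\mu+\ell^2\sqrt{N\mu}\le\beta N+\ell^4\mu/\beta,
\]
and \eqref{claim} again follows from \eqref{markov}, since $\ell^4/\beta^2\le\lambda^2$.

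Now let $j\ge2$. The pairs $\{0,j\}$ and $\{1,j+1\}$ are disjoint, and at most one table has size different from $q$. Hence either $n_0=n_j$ or $n_{j+1}=n_1$. The definitions and the two lemmas are symmetric under reversal of the direction of the paths, so we may suppose that $n_0=n_j$. In particular,
\begin{equation}\label{small-a}
 a\le n_j.
\end{equation}

For $h\ge1$, $|A_{k,h}|$ is the number of $k$-paths from $A$, through $Q_1,\dots,Q_{h-1}$, to the set of inputs of $Q_h$. For $h<j$, $|B_{k,h}|$ is the number of $k$-paths from the set of outputs of $Q_{h+1}$, through $Q_{h+2},\dots,Q_j$, to $B$. By the induction hypothesis, there is thus a set $\kk$, omitting at most $2jc_{j-1}\beta N$ indices, such that
\begin{equation}\label{caps}
 |A_{k,h}|\le f_h:=a\theta^hn_1\cdots n_h,\qquad |B_{k,h}|\le g_h:=b\theta^{j-h}n_{h+1}\cdots n_j
\end{equation}
for all $k\in\kk$ and $0\le h\le j$. If $\kk$ is empty, there is nothing to prove. The product
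\[
 T:=f_hg_h=\theta^jab\,n_1\cdots n_j
\]
does not depend on $h$, and the bound required in \eqref{claim} is $\theta T$. Set
\[
 M:=\max\{T,2\Gamma/\theta\},\qquad m:=ab/M,\qquad p:=ab/M^2,
\]
noting that $M\ge N/\lambda\ge\max\{a,b\}$.

Form $A'$ by retaining each point of $A$ with probability $b/M$, and $B'$ by retaining each point of $B$ with probability $a/M$, all independently. Both sets have expected size $m$. Let $W'$ be the set of entries on $k$-paths from $A'$ to $B'$ with $k\in\kk$. We bound $\ex|W'|$ from above and below, the expectation being over the thinning alone.

Each point of $A_{k,h}$ comes from a different point of $A$, so that $|A'_{k,h}|$ is binomially distributed. For $k\in\kk$, its mean is at most $\mu_h:=\min\{m,f_hb/M\}$. Similarly, $|B'_{k,h}|$ is binomial, with mean at most $\nu_h:=\min\{m,g_ha/M\}$, and $\mu_h\nu_h\le pT\le m$. By Jensen's inequality, the expected maximum of at most $N$ binomial variables with means at most $\mu$ does not exceed $\log(Ne^{(e-1)\mu})\le\ell+2\mu$. Since $A'$ and $B'$ are independent, it follows for $m\ge1$ that
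\[
 \ex\Bigl\{\max_{k\in\kk}|A'_{k,h}|\,\max_{k\in\kk}|B'_{k,h}|\Bigr\}\le(\ell+2\mu_h)(\ell+2\nu_h)\le9\ell^2m.
\]
If $m<1$, the left hand side is at most $\ex|A'|\,\ex|B'|=m^2\le m$. In either case, Lemma~\ref{entries} gives
\begin{equation}\label{upper}
 \ex|W'|\le\{(r+6)\ell\}^{r-1}\,11r\ell^2m=\frac{\Gamma m}{3\ell^2}.
\end{equation}

For $e\in Q_j$, let $J(e)$ be the number of $k\in\kk$ for which there is a $k$-path from $A$ to $B$ with last entry $e$. Let $Y$ be the number of these $J(e)$ paths that have both ends retained, so that $\ex Y=pJ(e)$. By Lemma~\ref{basic}(2), at most $\ell^2$ of them have any given starting point, and at most $\ell^2$ any given end point. Hence $\ex Y^2\le(\ex Y)^2+2\ell^2\ex Y$, and the Cauchy--Schwarz inequality gives
\[
 \pr[e\in W']=\pr[Y>0]\ge\frac{pJ(e)}{pJ(e)+2\ell^2}\ge\frac{\min\{1,pJ(e)\}}{3\ell^2}.
\]
Comparing this with \eqref{upper}, we find that
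\begin{equation}\label{dichotomy}
 \sum_{e\in Q_j}\min\{1,pJ(e)\}\le\Gamma m.
\end{equation}

Call $e$ light if $pJ(e)\le1$, and heavy otherwise. By \eqref{dichotomy}, the sum of $J(e)$ over the light entries is at most
\[
 \Gamma m/p=\Gamma M\le\beta N+\Gamma T.
\]
Thus, by \eqref{markov}, for all but $2\beta N$ of the indices $k\in\kk$, the number of $k$-paths with a light last entry is at most $\Gamma T/(\beta N)\le\theta T/2$.

Next, let $B^*$ be the set of inputs of the heavy entries. Then $|B^*|\le n_j$, and \eqref{dichotomy} and \eqref{small-a} give
\[
 |B^*|\le\Gamma m\le\theta ab/2\le\theta n_jb/2.
\]
A $k$-path with a heavy last entry yields a $k$-path from $A$ to $B^*$ through $Q_1,\dots,Q_{j-1}$. By the induction hypothesis, for all but $c_{j-1}\beta N$ indices, the number of these is at most
\[
 \theta^ja\,|B^*|\,n_1\cdots n_{j-1}\le\theta T/2.
\]
Adding the two contributions, and the numbers of exceptional indices, proves \eqref{claim}.

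Finally, chains on $Q_0,\dots,Q_{j+1}$ correspond to paths from the outputs of $Q_0$ to the inputs of $Q_{j+1}$, and for these sets the bound in \eqref{claim} is just \eqref{regular}. Summing over the segments, we have shown that
\begin{equation}\label{few}
 \pr\bigl[\#\{k\colon\kappa^k\mbox{ is not $\lambda$-regular}\}>r(r+1)c_{r-1}\beta N\bigr]\le2/N.
\end{equation}
Since $\lambda\le N$, the theorem follows.
\ep

\section{Total variation approximation}

We now return to the original numbering of the tables, and examine the likelihood ratio between the real and ideal experiments. The next lemma corresponds to the analysis of good transcripts in Chen and Steinberger~(2014) and Hoang and Tessaro~(2016). We give a short proof, using the fact that a likelihood ratio has mean one.

\begin{lemma}\label{ratio}
Suppose that $2\le\lambda\le N/(q_0+q)$, and that
\[
 \delta:=3^{r+1}\lambda^rq_0q^r/N^r\le1/2.
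\]
If $\Pid[(\tau,\kappa)]>0$ and $\kappa$ is $\lambda$-regular for $\tau$, then
\[
 1-\delta\le\frac{\Pre[(\tau,\kappa)]}{\Pid[(\tau,\kappa)]}\le e^\delta.
\]
\end{lemma}

\proof
Let the entries of $Q_0$ be $(y_t,x_t)$, $0\le t<q_0$. A deterministic observer produces $\tau$ exactly when each $P_i$ extends $Q_i$. Hence the ratio is
\begin{equation}\label{LR}
 (N)_{q_0}\,\pr\bigl[E_\kappa(x_t)=y_t,\ 0\le t<q_0\bigm|P_i\mbox{ extends }Q_i,\ 1\le i\le r\bigr].
\end{equation}
Write $\alpha:=\lambda q/N$. By regularity, the number of chains on $l$ consecutive tables is at most $q_0\alpha^{l-1}$ if $Q_0$ is among them, and at most $N\alpha^l$ if not. Since $q_0\alpha^r<1$, there is no chain on $r+1$ tables.

Take $r+1$ copies of $G$, called layers $0,\dots,r$. Join $z$ in layer $i-1$ to $z'$ in layer $i$ if $(z+\kappa_{i-1},z')\in Q_i$. The components of this graph are paths, possibly single vertices, which we call {\em fragments}. The unrevealed parts of $P_1,\dots,P_r$ match, independently and uniformly for each $i$, the fragments ending in layer $i-1$ with those starting in layer $i$. This joins the fragments into $N$ disjoint {\em routes} from layer $0$ to layer $r$. We have $E_\kappa(x_t)=y_t$ exactly when the route from the source $x_t$ ends at the sink $y_t-\kappa_r$.

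Let $a_t$ be the last layer of the fragment containing the $t$-th source, and $b_t$ the first layer of the fragment containing the $t$-th sink. If $a_t\ge b_t$, there would be a chain on the $r+1$ tables $Q_{b_t+1},\dots,Q_r,Q_0,\dots,Q_{b_t}$. Hence $a_t<b_t$. Counting chains on $Q_{b+1},\dots,Q_r,Q_0,\dots,Q_a$ gives
\begin{equation}\label{types}
 \#\{t\colon a_t=a,\ b_t=b\}\le q_0\alpha^{r-(b-a)},\qquad0\le a<b\le r.
\end{equation}

Fix $t$, and write $a=a_t$, $b=b_t$. Condition on any choice of the routes from $x_0,\dots,x_{t-1}$ that takes each to its sink, and delete them. This leaves $N-t$ vertices in each layer. Only whole fragments are deleted, and those of the $t$-th source and sink are not among them. The matchings between the remaining fragments are still independent and uniform.

For a remaining vertex $z$, let $\Lambda(z)$ be $N-t$ times the conditional probability that the route from $x_t$ passes through $z$. On each layer, $\Lambda$ is a likelihood ratio with respect to the uniform distribution. It is constant along fragments. For $i>a$, it takes a common value $1+d_i$ on all the fragments that start in layer $i$, because the $i$-th matching is uniform. It vanishes on the fragments that meet both layer $a$ and layer $a+1$, since the route is in the fragment of its source at layer $a$; accordingly, we set $d_a:=-1$.

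Since $\Lambda$ has mean one on layer $i$, we have, for $i>a$,
\[
 N_id_i+\sum_{h=a}^{i-1}Z_{hi}\,d_h=0.
\]
Here, $N_i\ge N-t-q\ge N/2$ is the number of remaining fragments that start in layer $i$, and $Z_{hi}$ is the number that reach layer $i$ and start in layer $h$ (or, if $h=a$, in any layer up to $a$). Each of the latter gives a different chain on $Q_{h+1},\dots,Q_i$, so that $Z_{hi}\le N\alpha^{i-h}$. Thus
\[
 |d_i|\le2\sum_{h=a}^{i-1}\alpha^{i-h}|d_h|,
\]
and induction gives $|d_i|\le(3\alpha)^{i-a}$.

The value of $\Lambda$ at the sink is $1+d_b$. Whatever the earlier routes, it therefore differs from $1$ by at most $\eta_t:=(3\alpha)^{b_t-a_t}$. By \eqref{types},
\[
 \sum_t\eta_t\le q_0\alpha^r\sum_{0\le a<b\le r}3^{b-a}\le3^{r+1}q_0\alpha^r=\delta.
\]
Hence \eqref{LR} lies between $\prod_t(1-\eta_t)\ge1-\delta$ and $\prod_t(1+\eta_t)\le e^\delta$.
\ep

Our main result now follows.

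\begin{theorem}\label{main}
For each $r\ge1$, there is a constant $C_r$ such that, for every abelian group of order $N\ge2$, every distribution of the key satisfying \eqref{unif}, and every observer,
\[
 d_{TV}(\Pre,\Pid)\le C_r(\log N)^{2r+6}\Bigl\{\Bigl(\frac{q_0q^r}{N^r}\Bigr)^{1/(r+1)}+\frac{q_0+q}N\Bigr\}.
\]
In particular, if $q_0\le q$, then
\[
 d_{TV}(\Pre,\Pid)\le3C_r(\log N)^{2r+6}\,\frac q{N^{r/(r+1)}}.
\]
\end{theorem}

\proof
With $\psi$ as in \eqref{psi}, we may suppose that $3^{r+1}\psi\le1/2$. Take $\lambda:=1/\psi$. Then $2\le\lambda\le N/(q_0+q)$ and $\delta\le3^{r+1}\psi$. For any event $\mathcal A$, Lemma~\ref{ratio} gives
\[
 \Pid[\mathcal A]-\Pre[\mathcal A]\le\delta+\Pid[K\mbox{ is not $\lambda$-regular for }\tau],
\]
and the last probability is at most $C_r\ell^{2r+6}\psi$, by Theorem~\ref{chains}.
\ep

The threshold cannot be improved by more than a power of $\log N$, whatever the distribution of the key. This is shown by the attack of Bogdanov {\it et al.}~(2012), of which we include a version for completeness.

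\begin{theorem}\label{attack}
If $\nu:=q_0q^r/N^r\ge2(r+1)$, there is an observer who, from the transcript alone, distinguishes the two experiments with advantage at least $1-4/\nu-C_r/N$.
\end{theorem}

\proof
The observer chooses independent uniform subsets $U_i\subset G$ of sizes $q_i$, and asks for $P_0^{-1}$ on $U_0$ and for $P_i$ on $U_i$, $1\le i\le r$. Call $x\in U_0$ traceable for $\kappa$ if all the entries used in computing $E_\kappa(x)$ belong to $Q_1,\dots,Q_r$. The observer declares the experiment to be real if some $\kappa\in G^{r+1}$ has at least $r+2$ traceable points, at all of which $E_\kappa$ and $P_0^{-1}$ agree.

In the ideal experiment, this has probability at most $N^{r+1}/(N)_{r+2}\le C_r/N$. In the real experiment, condition on $K$ and the permutations. The $N$ routes are disjoint, so the events that different points are traceable for $K$ are pairwise non-positively correlated. The number of traceable points thus has mean $\nu$ and variance at most $\nu$. By Chebyshev's inequality, it is less than $r+2$ with probability at most $4/\nu$.
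\ep

In asymptotic terms, suppose that $q_0\sim N^{\gamma_0}$ and $q\sim N^\gamma$, with $0\le\gamma_0,\gamma<1$. The best possible advantage then tends to $0$ if $\gamma_0+r\gamma<r$, and to $1$ if $\gamma_0+r\gamma>r$. The boundary is the same for equal round keys as for independent ones.

We have not tried to optimize the logarithmic factor, which is too large for the bound to be numerically useful at current block lengths. Some assumption on the permutations is also needed: if they are all equal, and the keys are too, the slide attack of Biryukov and Wagner~(1999) succeeds with order $\sqrt N$ queries.

\section{Local approximation}

The argument controls the likelihood ratio itself, and not only its mean deviation from $1$. In the terminology of Barbour and Utev~(2004), two distributions are ${\bf RC}(\varepsilon,\eta)$ if the logarithm of their likelihood ratio is at most $\varepsilon$ in modulus, outside a set to which each gives probability at most $\eta$. The following theorem gives a statement of this kind. It also shows that, if the key is not disclosed, the lower bound on the ratio holds outside a much smaller set.

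\begin{theorem}\label{local}
Suppose that \eqref{unif} holds, and let $\lambda$ and $\delta$ be as in Lemma~\ref{ratio}. Set $\eta:=\delta+C_r\ell^{2r+6}/\lambda$, for a suitable constant $C_r$. Then $\Pre$ and $\Pid$ are ${\bf RC}(2\delta,\eta)$. Furthermore,
\[
 \Pre[\tau]\ge(1-\eta)\,\Pid[\tau]
\]
for all transcripts $\tau$ outside a set of ideal probability at most $4/N$.
\end{theorem}

\proof
Let $R$ be the set of pairs $(\tau,\kappa)$ to which Lemma~\ref{ratio} applies. On $R$, the logarithm of the ratio lies in $[-2\delta,\delta]$, and $\Pre[R^c]\le\Pid[R^c]+\delta$. The first assertion thus follows from Theorem~\ref{chains}.

For the second, we may again suppose that $N$ is large and $\beta\le1$. Let $\pi(\tau)$ be the ideal probability, given $\tau$, that $K$ is not $\lambda$-regular. Given $\tau$, the count in \eqref{few} is binomial with parameters $N$ and $\pi(\tau)$, and so is at least $\lfloor N\pi(\tau)\rfloor$ with probability at least $1/2$. Hence
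\[
 \pi(\tau)\le r(r+1)c_{r-1}\beta+1/N,
\]
except on a set of ideal probability at most $4/N$. Summing the lower bound of Lemma~\ref{ratio} over the regular keys gives $\Pre[\tau]\ge(1-\delta)(1-\pi(\tau))\Pid[\tau]$, which completes the proof.
\ep

\section*{References}
\begingroup\small\parindent0pt\parskip3pt

F.~Ball and P.~Donnelly (1995). Strong approximations for epidemic models. {\it Stoch.\ Proc.\ Appl.} {\bf 55}.

A.~D.~Barbour (2007). Coupling a branching process to an infinite dimensional epidemic process. arXiv:0710.3697.

A.~D.~Barbour and S.~Utev (2004). Approximating the Reed--Frost epidemic process. {\it Stoch.\ Proc.\ Appl.} {\bf 113}.

A.~Biryukov and D.~Wagner (1999). Slide attacks. {\it Fast Software Encryption 1999}.

A.~Bogdanov, L.~R.~Knudsen, G.~Leander, F.-X.~Standaert, J.~Steinberger and E.~Tischhauser (2012). Key-alternating ciphers in a provable setting: encryption using a small number of public permutations. {\it EUROCRYPT 2012}.

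S.~Chen, R.~Lampe, J.~Lee, Y.~Seurin and J.~Steinberger (2014). Minimizing the two-round Even--Mansour cipher. {\it CRYPTO 2014}.

S.~Chen and J.~Steinberger (2014). Tight security bounds for key-alternating ciphers. {\it EUROCRYPT 2014}.

O.~Dunkelman, N.~Keller and A.~Shamir (2012). Minimalism in cryptography: the Even--Mansour scheme revisited. {\it EUROCRYPT 2012}.

S.~Even and Y.~Mansour (1997). A construction of a cipher from a single pseudorandom permutation. {\it J.~Cryptology} {\bf 10}.

R.~Gennaro and L.~Trevisan (2000). Lower bounds on the efficiency of generic cryptographic constructions. {\it FOCS 2000}.

V.~T.~Hoang and S.~Tessaro (2016). Key-alternating ciphers and key-length extension: exact bounds and multi-user security. {\it CRYPTO 2016}.

R.~Lampe, J.~Patarin and Y.~Seurin (2012). An asymptotically tight security analysis of the iterated Even--Mansour cipher. {\it ASIACRYPT 2012}.

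Y.~Naito, Y.~Sasaki and T.~Sugawara (2024). The exact multi-user security of (tweakable) key alternating ciphers with a single permutation. {\it EUROCRYPT 2024}.

J.~Patarin (2008). The ``coefficients H'' technique. {\it Selected Areas in Cryptography 2008}.

J.~Steinberger (2012). Improved security bounds for key-alternating ciphers via Hellinger distance. Cryptology ePrint Archive, 2012/481.

S.~Tessaro and X.~Zhang (2021). Tight security for key-alternating ciphers with correlated sub-keys. {\it ASIACRYPT 2021}.

J.~A.~Tropp (2012). User-friendly tail bounds for sums of random matrices. {\it Found.\ Comput.\ Math.} {\bf 12}.

L.~Yu, Y.~Wu, Y.~Yu, Z.~Cao and X.~Dong (2023). Security proofs for key-alternating ciphers with non-independent round permutations. {\it TCC 2023}.

\endgroup
\end{document}
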